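\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\def\cqfd{\hfill$\Box$}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\title[Universality of exceptional domains]{Universality of the solutions to an overdetermined elliptic problem in space}
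\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\em Abstract: we prove that for $n\geq 3$, every closed subset of $\R^n$ is a limit of complements of exceptional domains with finitely many boundary components. In the plane, there are only three such domains up to similarity. The proof associates an exceptional domain to each non-degenerate balanced configuration of points and lines.}

\section{Introduction}
Following Hauswirth, H\'elein and Pacard \cite{hhp}, a smooth unbounded domain $\Omega\subsetneq\R^n$ is said to be exceptional if one can solve
\begin{equation}\label{eq1}
\left\{\begin{array}{ll}
\Delta u=0,\quad u>0&\mbox{ in $\Omega$,}\\
u=0,\quad|\nabla u|=1&\mbox{ on $\partial\Omega$.}
\end{array}\right.
\end{equation}
Extended by zero, $u$ is an entire classical solution of the one-phase Bernoulli problem.

Planar exceptional domains are scarce. Traizet \cite{traizet} related them to minimal surfaces and showed that if $\partial\Omega$ has finitely many components, then $\Omega$ is similar to a half-plane, to the exterior of a disk, or to $\{|y|<\frac{\pi}{2}+\cosh x\}$. One would like to know what the corresponding list is in space. The examples in the literature are symmetric, periodic or modelled on cones, and several rigidity theorems are available (see Section \ref{section-related}). We prove that no list depending on finitely many parameters can exist, in any dimension $n\geq3$. We write $B_R$ for the open ball of radius $R$ about the origin.

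\begin{theorem}\label{thm-main}
Let $n\geq 3$, let $R,\delta>0$, and let $P$ be any finite subset of $B_R$. There is an exceptional domain in $\R^n$, with real analytic boundary, whose complement is the disjoint union of
\begin{itemize}
\item for each $p\in P$, a strictly convex body with barycenter $p$ and diameter less than $\delta$,
\item a finite number $m$ of tubes, each diffeomorphic to the product of $\R$ with a closed $(n-1)$-ball, which do not meet $B_R$.
\end{itemize}
If $n\geq4$, the function $u$ is bounded. If $n=3$, then $\sup_{B_s}u$ is comparable to $(\log s)^m$ as $s\to\infty$.
\end{theorem}

Applying this to finer and finer nets in a closed set, with $R\to\infty$ and $\delta\to0$, we get:

\begin{corollary}
For $n\geq3$, every closed subset of $\R^n$ is a local Hausdorff limit of complements of exceptional domains, each having finitely many boundary components.
\end{corollary}

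The number $m$ depends on $P$. We do not address the classification when the number of boundary components is bounded in advance.

\medskip

We regard $\partial\Omega$ as a conductor which is in equilibrium when it carries a charge of constant density. Small spheres and thin tubes then behave like charged points and charged lines. In Section \ref{section-config}, we reduce Theorem \ref{thm-main} to two statements:

{\em
\begin{itemize}
\item Any finite set of points can be held in equilibrium by distant lines.
\item Any non-degenerate equilibrium of this kind can be thickened into the complement of an exceptional domain.
\end{itemize}}

Most of the work goes into the second statement for $n=3$ (Sections \ref{section-tube} to \ref{section-friction}). There are two difficulties. The potential of a line is logarithmic, so the tubes do not stay close to cylinders: their directions drift and their radius $\lambda$ tends to infinity. Moreover, the linearized problem on a cylinder has periodic solutions, so any perturbation sends a ripple along the whole tube, and this ripple decays too slowly for the nonlinear terms to be integrable.

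We therefore solve a modified problem, with an artificial friction which acts only when the ripple exceeds a threshold. Then we use an approximate conservation law, for $\lambda^3$ times the square of the relative amplitude of the ripple, to prove that the threshold is never reached. Section \ref{section-higher} treats $n\geq4$, which is easier.

\subsection{Related works}\label{section-related}
For other results in the plane, see \cite{klt,el,jk}. On the minimal surface side, Bi \cite{bi} has recently classified the surfaces of density two at infinity with no topological assumption.

For $n\geq3$, an exceptional domain with compact connected complement is the exterior of a ball \cite{reichel,klt}. Fern\'andez-Real, Florit-Simon and Serra \cite{ffs} prove that solutions of finite Morse index in $\R^3$ are axially symmetric. Liu, Wang and Wei \cite{lww} construct axially symmetric examples of catenoid type. Periodic examples in $\R^3$ are found in \cite{bk}, and singular cones with many boundary components in \cite{hkm}. See also the survey \cite{survey}.

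The works closest to ours are those of Fall, Minlend and Weth \cite{fmw} for $n=3$ and of Minlend, Weth and Wu \cite{mww} for $n\geq4$. They obtain periodic tubes of revolution by bifurcation from a cylinder. The electrostatic formulation is the one used in \cite{fmw}, and our ripple is their bifurcating mode.

Several other ideas are borrowed. Balanced configurations come from gluing constructions for constant mean curvature and minimal surfaces \cite{kapouleas,traizet02}. A resonance like ours occurs for constant mean curvature tubes around closed geodesics \cite{mp}, where it is avoided by excluding some radii. Our conservation law is a relative of the flux formula of \cite{kks} and of Whitham's conservation of wave action \cite{whitham}. Claim \ref{claim-runge} below is the usual duality proof of Runge's theorem.

\section{Preliminary remarks}\label{section-prelim}
Fix $\alpha\in(0,1)$. The potential of a measure is its convolution with $G(z)=|z|^{2-n}/((n-2)|\S^{n-1}|)$.

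\begin{proposition}\label{prop-electro}
Let $\Omega\subsetneq\R^n$ be an unbounded domain of class $C^{1,\alpha}$. Let $u$ be continuous on $\R^n$, positive in $\Omega$ and zero elsewhere. If $\Delta u$ is the area measure of $\partial\Omega$, then $\Omega$ is exceptional and $\partial\Omega$ is real analytic.
\end{proposition}
Proof: Locally, $-u$ is a single layer potential of density $1$ plus a harmonic function. So $u$ is $C^{1,\alpha}$ up to the boundary and its normal derivative jumps by $1$. Analyticity of a $C^{1,\alpha}$ free boundary for \eqref{eq1} is classical (\cite{kn} and \cite[\S 8]{ac}).\cqfd

\begin{theorem}[Lanza de Cristoforis and Rossi \cite{lr}]\label{thm-lr}
Let $j\geq1$. Given a $C^{j,\alpha}$ embedding $X:\S^{n-1}\to\R^n$ and a density in $C^{j-1,\alpha}(\S^{n-1})$, compose the corresponding single layer potential with $X$. The result, in $C^{j,\alpha}(\S^{n-1})$, depends real analytically on $X$ and on the density.
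\end{theorem}
This also applies to compactly supported densities on deformations of a cylinder, since a piece of cylinder can be closed up into a sphere.

\begin{lemma}\label{lem-sphere}
Let $h$ be harmonic in $B_3$ with $\sup|h|$ small. There are a body $D$ with barycenter $0$ and a vector $\omega$ such that the potential of the area measure of $\partial D$ equals $\frac1{n-2}+h(z)-\omega\cdot z$ in $D$. The radial function of $D$ depends continuously on $h$ in $C^{2,\alpha}$, and equals $1$ when $h=0$. Moreover, $\omega$ is the mean of $\nabla h$ on $\partial D$.
\end{lemma}
Proof: It suffices to solve the equation on $\partial D$. At the unit sphere, the derivative of the potential with respect to the radial function multiplies spherical harmonics of degree $j$ by $\frac{1-j}{2j+n-2}$. This operator is $-\frac12$ plus a compact operator, and its kernel and cokernel consist of the harmonics of degree one. The barycenter condition and the unknown $\omega$ take care of these, so the implicit function theorem applies by Theorem \ref{thm-lr}.

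By the jump relation, the principal value of the gradient of the potential on $\partial D$ is $\nabla h-\omega-\frac12\mathbf n$, where $\mathbf n$ is the outer normal. Its integral vanishes because $\nabla G$ is odd, and so does the integral of $\mathbf n$.\cqfd

\medskip

Next consider the unit cylinder $\R\times\S^{n-2}$, with coordinates $(\sigma,\theta)$. Move it radially by $w$ and give it the density $1+\mu$. The first variation of the potential at the moving point is a Fourier multiplier. On $e^{i\xi\sigma}$ times a spherical harmonic of degree $j$, it is $p_j(\xi)w+s_j(\xi)\mu$, where
\begin{equation}\label{eq-symbols}
s_j=I_lK_l,\qquad p_j=I_l\big((1-j)K_l-|\xi|K_{l-1}\big),\qquad l=j+\tfrac{n-3}2,
\end{equation}
and the Bessel functions are evaluated at $|\xi|$. Indeed, the unperturbed field vanishes inside the cylinder, the charge per unit of $d\sigma\,d\theta$ changes by $(n-2)w+\mu$, and the Green function of this mode between radii $a<b$ is $(ab)^{(3-n)/2}I_l(|\xi|a)K_l(|\xi|b)$.

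Up to an additive constant, $\xi K_{l-1}/K_l$ is the exterior Dirichlet-to-Neumann eigenvalue. It increases from $0$ to $\infty$ with positive derivative. Hence there is $\xi_0>0$ such that
$$p_0(\xi)=(\xi_0^2-\xi^2)\,p_*(\xi),\qquad p_*>0.$$
For $j\geq1$ we have $p_j<0$, except that $p_1(0)=0$.

Fix even functions $\Pi_0,\Pi,\Pi_*\in C^\infty_c(\R)$ as follows: $\Pi_0=1$ near $0$ and has small support, $\Pi=1$ near $\pm\xi_0$, $\Pi_*=1$ on the support of $\Pi$, and $\Pi_*=0$ on the support of $\Pi_0$. We write $[a]$ for the multiplier with symbol $a$.

On functions with zero mean in $\theta$, let $\cR$ be the multiplier with symbol $(1-\Pi_0)/p_1$ for $j=1$ and $1/p_j$ for $j\geq2$. The operator with symbol $p_j$ is elliptic of order $0$, and $p_j$ is $C^3$ for $j\geq2$. So $\cR$ is a properly supported pseudodifferential operator of order $0$, plus an operator with a smooth kernel that decays like $|\sigma|^{-3}$.

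\section{Balanced configurations}\label{section-config}
For a line $\ell$ with orthogonal projection $\pi_\ell$, put
$$A_\ell(p)=\frac{p-\pi_\ell p}{|p-\pi_\ell p|^{n-1}}.$$
Given a finite set $P$, let $W=(\R^n)^P$ and $A(\ell)=(A_\ell(p))_{p\in P}\in W$. Two lines are skew if they are disjoint and not parallel.

\begin{definition}
A configuration consists of $P$ and of $m\geq3$ pairwise skew lines $\ell_1,\dots,\ell_m$ which avoid $P$. It is balanced if $\sum A(\ell_i)=0$. It is non-degenerate if $\sum A(\ell_i)$, as a function of the lines, has surjective differential.
\end{definition}
Observe that the lines are not required to be in equilibrium.

\begin{theorem}\label{thm-gluing}
Consider a balanced, non-degenerate configuration in $\R^n$, $n\geq3$. For small $\eps>0$, there is an exceptional domain with analytic boundary whose complement is the disjoint union of $m$ tubes and of strictly convex bodies with barycenters at the points of $P$. As $\eps\to0$, the bodies shrink to points and the tubes converge locally to the lines. The growth of $u$ is as in Theorem \ref{thm-main}.
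\end{theorem}

Theorem \ref{thm-main} follows from this and the next proposition.

\begin{proposition}
Every finite set $P\subset B_R$ belongs to a balanced, non-degenerate configuration whose lines avoid $\overline{B_R}$.
\end{proposition}
Proof: All lines in this proof avoid $\overline{B_R}$.

\begin{claim}\label{claim-runge}
Let $c=(c_p)\in W$. If $\ell\mapsto c\cdot A(\ell)$ is non-negative, or is locally constant, then $c=0$.
\end{claim}
Fix a direction $a$ such that the projection $\pi$ on $a^\perp$ is injective on $P$. By Newton's theorem in $a^\perp$, the mean of $A$ over the lines of direction $a$ at a given distance from the origin is zero. Under either hypothesis, $c\cdot A$ therefore vanishes on all these lines:
$$\sum_{p\in P}c_p\cdot\frac{\pi p-z}{|\pi p-z|^{n-1}}=0\qquad\mbox{for $z\in a^\perp$, $|z|>R$.}$$
By analyticity this holds in $a^\perp\setminus\pi(P)$. Letting $z\to\pi p$ gives $\pi c_p=0$. Two choices of $a$ prove the claim.

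\medskip

For a finite family of lines, with repetitions allowed, we call $\sum A(\ell)$ its field. The claim has two consequences. First, the vectors $A(\ell)$ generate $W$ as a convex cone, hence finitely many of them do. Rounding coefficients to integers, we find $d_0$ such that every point of $W$ is within distance $d_0$ of the field of some family. Second, the images of the differentials of $A$ span $W$. So there is a ball in $W$, say with center $c$ and radius $d_1$, each point of which is the field of a family at which the differential is surjective.

Take an integer $j\geq3$ with $jd_1>d_0$, and a family whose field $c'$ satisfies $|c'+jc|\leq d_0$. Add to it $j$ copies of a family with field $-c'/j$ and surjective differential. The total field is zero.

Near this family, the families with zero field form a manifold. Since $j\geq3$, the differential remains surjective when any two lines are held fixed. So the projection of this manifold to any pair of lines is a submersion. Skew pairs are open and dense, hence the manifold contains pairwise skew families.\cqfd

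\section{The potential of a thin tube}\label{section-tube}
Until Section \ref{section-higher}, we assume $n=3$. For $\sigma\in\R$, put
$$L=(\eps^{-2}+\sigma^2)^{1/2},\qquad t=\log L,\qquad r=t^{-2},\qquad t_0=\log(1/\eps).$$
We write $|f|_j(\sigma)$ for the $C^{j,\alpha}$ norm of $f$ on the window $[\sigma-1,\sigma+1]$, times $\S^1$ if $f$ depends on $\theta$. The notation $f=O_j(h)$ means $|f|_j\leq Ch$. Constants do not depend on $\eps$, on $\sigma$ or on the unknowns, and $o(1)$ refers to $\eps\to0$ with the same uniformity. A prime means $d/d\sigma$.

A tube is described by a radius $\lambda(\sigma)>0$, an axis $\gamma(\sigma)$ with arclength $s$, and an orthonormal frame $(e,\nu_1,\nu_2)$, with
$$\lambda'=k\lambda,\qquad\gamma'=\lambda e,\qquad e'=\kappa^1\nu_1+\kappa^2\nu_2,\qquad\nu_i'=-\kappa^ie.$$
Thus $s'=\lambda$ and $\kappa(\sigma)\in\R^2$. For $\theta\in\S^1\subset\R^2$, let $\nu=\theta_1\nu_1+\theta_2\nu_2$. The boundary of the tube is
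$$X(\sigma,\theta)=\gamma+\lambda\big(1+w(\sigma)+v(\sigma,\theta)\big)\nu,\qquad\langle v\rangle=0,$$
where $\langle\cdot\rangle$ is the mean in $\theta$. It carries the charge $(1+\mu(\sigma))\,dS$. We assume
\begin{equation}\label{eq-hyp}
\begin{gathered}
|k|+|\kappa|+|\kappa'|=O\big(\tfrac1{Lt}\big),\qquad|k'|\leq2L^{-2},\\
w=O_1(r),\qquad\mu=O_0(r),\qquad v=O_1\big(\tfrac1{Lt}\big).
\end{gathered}
\end{equation}
When $\kappa=v=0$ we call the tube straight. Its charge is then $\lambda^2q\,d\sigma\,d\theta$ with
$$q=(1+\mu)(1+w)\sqrt{1+(w'+k(1+w))^2}.$$

A tilde indicates the value at a second point $(\wt\sigma,\wt\theta)$, and $x=\wt\sigma-\sigma$. Fix an even cutoff $\chi_0$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. Put
$$\chi(\sigma,\wt\sigma)=\chi_0\Big(x\big/L\big(\tfrac{\sigma+\wt\sigma}2\big)\Big),\qquad J(x)=\frac{1-\chi_0(x)}{2|x|}.$$
The near potential, and its normalized value on the tube, are
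$$\Phi_\sigma(z)=\int\chi\,G(z-\wt X)(1+\wt\mu)\,d\wt S,\qquad N(\sigma,\theta)=\lambda^{-1}\Phi_\sigma(X(\sigma,\theta)).$$
Let $N_0=N_0[k,w,\mu]$ be the function $N$ of the straight tube. At $k=\kappa=w=v=\mu=0$, let $t_*$ be the value of $N$, and let $\cP(w+v)+\cS\mu+\cT\kappa\cdot\theta$ be its differential with respect to $(w,v,\mu,\kappa)$.

\begin{lemma}\label{lem-near}
There are functions $Q$, $f$, $\Gamma$ of $\sigma$ such that
\begin{align}
\langle N\rangle&=N_0+\Gamma+O_1(L^{-3/2}),\label{eq-a}\\
N-\langle N\rangle&=\cP v+\cT\kappa\cdot\theta+O_1(L^{-1}t^{-2}),\label{eq-b}\\
N_0&=N_0[k,0,0]+\cP w+\cS\mu+O_1(r/t),\label{eq-c}\\
N_0[k,0,0]&=t_*+Q+f+O_1(L^{-3/2}).\label{eq-d}
\end{align}
They satisfy
$$|f|+L|f'|=O(e^{-\sqrt t}),\qquad f''=O(t/L^2),\qquad|t_*''|+|Q''|+|\Gamma''|=O(\sqrt t/L^2).$$
Moreover, $\Theta=t_*+Q+\Gamma$ satisfies $\Theta=t+O(1)$ and, with an absolute constant $C_0$,
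\begin{equation}\label{eq-Theta}
\Big|\Theta'-\frac\sigma{L^2}\Big|\leq\frac{C\log t}{Lt}+\frac{C_0}{\eps L^2}.
\end{equation}
\end{lemma}
Proof: Fix a window and scale so that $\lambda=1$ at its center. By Theorem \ref{thm-lr}, the contribution of the charges at bounded distance is a smooth function of $(k,\kappa,\mu)\in C^{0,\alpha}$ and $(w,v)\in C^{1,\alpha}$, with values in $C^{1,\alpha}$. For this contribution, all the expansions below are instances of Taylor's formula. For the other charges we expand the kernel, which is not singular. Differentiating it to order $1+\alpha$ in $(\sigma,\theta)$ does not worsen any of the bounds.

On the support of $\chi$, both $\wt\lambda/\lambda-1$ and $\wt e-e$ are $O(|x|/(Lt))$. Let $D_0$ be the distance $|X-\wt X|$ for the straight tube, and let
$$D_2=(s-\wt s)^2-|\gamma-\wt\gamma|^2=\iint_{[s,\wt s]^2}(1-e(s_1)\cdot e(s_2))\,ds_1ds_2=O\big(x^4/(Lt)^2\big).$$
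We have $(\gamma-\wt\gamma)\cdot\nu=O(x^2/(Lt))$ and $\nu\cdot\wt\nu=\theta\cdot\wt\theta+O(x^2/L^2)$. So for $|x|\geq\frac18$,
\begin{align*}
|X-\wt X|^2&=D_0^2-D_2+D_1+O(x^2/L^2),\\
(1+\wt\mu)\,d\wt S&=\wt\lambda^2\big(\wt q+q_1+O(L^{-2})\big)\,d\wt\sigma\,d\wt\theta.
\end{align*}
Here $D_1$ is $2(\gamma-\wt\gamma)\cdot(\lambda(1+w)\nu-\wt\lambda(1+\wt w)\wt\nu)$ plus terms linear in $v,\wt v$, and $q_1$ is linear in $\kappa$ and $v$. Both $D_1/x^2$ and $q_1$ are $O(1/(Lt))$, and both have mean zero when $\theta$ and $\wt\theta$ are rotated together.

Expand the integrand to first order in $D_1,q_1$. The remainder is $O(L^{-2}|x|^{-1})$, with integral $O(t/L^2)$. Up to an error of the same size, the term of order zero gives $N_0+\Gamma$, where
$$\Gamma=\frac1{2\lambda}\int\chi\,(1-\chi_0(x))\,\wt\lambda^2\wt q\,\Big(\frac1{|\gamma-\wt\gamma|}-\frac1{|s-\wt s|}\Big)d\wt\sigma.$$
The term of order one has mean zero in $\theta$. This proves \eqref{eq-a}. The integrand of this term differs from that of $\cP v+\cT\kappa\cdot\theta$ by
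$$O\Big(\frac1{Lt\,|x|}\Big(r+\frac{|x|}{Lt}\Big)\Big),$$
which gives \eqref{eq-b}. For $i\leq2$, the $i$-th derivative of the last factor of $\Gamma$ with respect to $\sigma$, at fixed $\wt\sigma$, is $O(|x|^{1-i}/(Lt)^2)$. Hence $|\Gamma|+L|\Gamma'|=O(t^{-2})$ and $\Gamma''=O(1/(L^2t))$.

In \eqref{eq-c}, the integrand of the error is $O(r^2/|x|)+O(r/(Lt))$, whose integral is $O(r/t)$.

For \eqref{eq-d}, let $\varpi=\wt\lambda^2|x|/(\lambda|\wt s-s|)$ and $\chi_1=\chi_0(xe^{\sqrt t}/L)$, and define
$$Q=\int(\chi-\chi_1)(\varpi-1)J\,dx,\qquad f=\int\chi_1(\varpi-1)J\,dx.$$
Differentiating now at fixed $x$, we have
$$\varpi-1=O\Big(\frac{|x|}{Lt}\Big),\qquad\partial_\sigma\varpi=O\Big(\min\Big\{\frac{|x|}{L^2},\frac1{Lt}\Big\}\Big),\qquad\partial^2_\sigma\varpi=O(L^{-2}).$$
This gives the bounds for $f$ and $Q''$, and also $Q=O(1/t)$ and $Q'=O(\log t/(Lt))$. The kernel of $N_0[k,0,0]$ is $\chi\,(\varpi J+O(|x|^{-3}))$. Expand the contribution of the second term in $k$, and replace $k$ by its value at the center of the window. The error is $O(L^{-2}\int_1^Lx^2x^{-3}dx)$. Without the cutoff, the linear term would vanish for constant $k$, by the reflection $x\mapsto-x$. With the cutoff it is $O(k/L)$. This proves \eqref{eq-d}.

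Finally, $t_*=\int\chi J\,dx$ up to a constant and to a term whose $i$-th derivative is $O(L^{-2-i})$. If $L$ is replaced by $|\cdot|$ in $\chi$, this integral has derivative exactly $1/\sigma$, by scaling. The estimates of $t_*$ and $\Theta$ follow.\cqfd

\section{The linear equations}
Acting on functions of $\sigma$, each of $\cP$, $\cS$, $\cT$ has the form
\begin{equation}\label{eq-form}
F\mapsto\int\big(\cK(x)\chi_0(x/L)+\cB(\sigma,x)\big)F(\sigma+x)\,dx+O(L^{-2})F(\sigma).
\end{equation}
Here $\cK$ is even and $\cK(x)=c/|x|+O(|x|^{-3})$ at infinity, an expansion which may be differentiated. The function $\partial_\sigma^i\cB(\sigma,\cdot)$ is supported in $|x|\leq L/2$ and has total variation $O(L^{-1-i})$.

For $\cP$ and $\cS$, $\cK$ is the kernel of $[p_0]$ or $[s_0]$, and $c=\frac12$. For $\cT$, the formula for $D_1$ shows that the charges at $\sigma+x$, $x\geq1$, contribute
$$\int_0^x\Big(\frac{x-x_1}{2x^3}+O(x^{-4})\Big)\kappa(\sigma+x_1)\,dx_1+O(x^{-3})\,\kappa(\sigma+x),$$
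and symmetrically for $x\leq-1$. Integrating against $\chi\,dx$ gives \eqref{eq-form} with $c=\frac14$.

\begin{lemma}\label{lem-log}
An operator $\mathcal O$ of the form \eqref{eq-form} has an approximate inverse $\cQ_{\mathcal O}$ at low frequencies. Namely, if $h=L^{-a}t^{-b}$ and $F=O(h)$, then
$$\cQ_{\mathcal O}F=O_2(h),\qquad\mathcal O\cQ_{\mathcal O}F=[\Pi_0]F+O_1(h/t).$$
\end{lemma}
Proof: Let $\cK_L=\cK\chi_0(\cdot/L)$ and $\xi_L=|\xi|+1/L$. For $|\xi|\leq1$, we have $\wh\cK_L=2c\log(1/\xi_L)+O(1)$, with $i$-th derivative $O(\xi_L^{-i})$. As the support of $\Pi_0$ is small, $\Pi_0/\wh\cK_L$ is well defined, and its $i$-th derivative is $O(\xi_L^{-i}|\log\xi_L|^{-2})$ for $i\geq1$. By a dyadic decomposition, its inverse Fourier transform $\psi_L$ satisfies
$$|\psi_L(x)|\leq\frac{C(1+|x|/L)^{-3}}{(2+|x|)\log^2(2+|x|)},\quad\int\psi_L=O(t^{-1}),\quad\|L\partial_L\psi_L\|_{L^1}=O(t^{-2}).$$
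The derivatives of $\psi_L$ in $x$ satisfy the same bounds. Define
$$\cQ_{\mathcal O}F(\sigma)=\int\chi_0(x/L)\psi_L(x)F(\sigma+x)\,dx,\qquad L=L(\sigma).$$
The first estimate is clear. For the second, $\cK_L*\psi_L$ is the kernel of $[\Pi_0]$. Truncating $\psi_L$, or changing $L$ by a bounded factor, changes it by $O(t^{-2})$ in $L^1$, while convolution with $\cK_L$ has norm $O(t)$. Finally, since $\int|x\psi_L|=O(L/t^2)$, the integral of $\cQ_{\mathcal O}F$ over any subinterval of $[\sigma-L/2,\sigma+L/2]$ is $O(hL/t)$. So $\cB$ contributes $O(h/t)$. Derivatives are estimated in the same way.\cqfd

\begin{lemma}\label{lem-transverse}
\begin{enumerate}
\item Let $h=L^{-1}t^{-3/2}$. Let $H=O_1(h)$ with $\langle H\rangle=0$, and let $H_1\cdot\theta$ be its component of degree one. Then $\cR H=O_1(h)$ and
$$\cP\cR H+\cT\cQ_\cT H_1\cdot\theta=H+O_1(h/t).$$
\item Let $E=O(1/L)$ and $E'=O_0(L^{-2})$. Then $\kappa_E=\frac2t\big(2E-\cT(2E/t)\big)$ satisfies
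$$\kappa_E=\frac{2E}t+O\Big(\frac1{Lt^2}\Big),\qquad\kappa_E'=O(L^{-2}),\qquad\cT\kappa_E=E+O_1\Big(\frac1{Lt^2}\Big).$$
\end{enumerate}
\end{lemma}
Proof: On functions of mean zero, the kernel of $\cP$ is $O(|x|^{-3})$, so the cutoff is negligible. Point (1) follows from the definition of $\cR$ and Lemma \ref{lem-log}.

For Point (2), let $\mathcal D=\cT-t/2$ and $h=1/(Lt)$. By \eqref{eq-form}, $\mathcal DF$ is a bounded multiple of $F$ plus the integral of $F(\sigma+x)-F(\sigma)$ against the kernel of $\cT$. Hence $Y=\mathcal D(2E/t)$ is $O(h)$. Splitting the integral at distance $|x|$, we get for $|x|\leq L/2$
$$|Y(\sigma+x)-Y(\sigma)|\leq Ch\,\frac{|x|}L\log\frac L{|x|}.$$
It follows that $\mathcal D(2Y/t)=O(h/t)$. Now $\kappa_E=2(E-Y)/t$ and $\cT\kappa_E=E-\mathcal D(2Y/t)$. The derivatives of $Y$ and of $\mathcal D(2Y/t)$ are $O_0(L^{-2})$, because $\cT$ has norm $O(t)$.\cqfd

\medskip

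We now introduce the friction. Fix a smooth, odd, non-decreasing function $\Lambda$ with $\Lambda=0$ on $[0,\frac12]$ and $\Lambda=1$ on $[\frac34,\infty)$. Given $F(\sigma)$, solve
\begin{equation}\label{eq-osc}
b''+\xi_0^2b=[\Pi_*/p_*]F-d,\qquad d=\mathrm{sign}(\sigma)\,rt^{-1/2}\Lambda(b'/r),
\end{equation}
with $b(0)=b'(0)=0$, and define
\begin{equation}\label{eq-wmu}
w=\cQ_\cP F+[(1-\Pi_0-\Pi)/p_0]F+[\Pi]b,\qquad\mu=[\Pi p_*/s_0]\,d.
\end{equation}

\begin{lemma}\label{lem-osc}
If $|F|_1\leq rt^{-3/4}$, then $|b|+|b'|=O(r)$, $w=O_1(r)$, $\mu=O_1(rt^{-1/2})$, and
$$w-[\Pi]b=O_1(rt^{-3/4}),\qquad|w-b|+|w'-b'|=o(r),$$
$$\cP w+\cS\mu=F+O_1(r/t).$$
\end{lemma}
Proof: Let $\sigma\geq0$ and $a=(b'^2+\xi_0^2b^2)^{1/2}$. During one period $2\pi/\xi_0$, the pair $(b,b')$ stays within $O(rt^{-1/2})$ of a harmonic oscillation. If $a\geq r$ at the start, then $|b'|\geq\frac34\max(a,r)$ during a fixed fraction of the period, so $a$ decreases by at least $c\,rt^{-1/2}-Crt^{-3/4}$. Meanwhile $r$ changes by $O(r/L)$. By induction, $a\leq2r$. The case $\sigma\leq0$ is symmetric.

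The estimates of $w$ and $\mu$ follow, using $b-[\Pi]b=[(1-\Pi)/(\xi_0^2-\xi^2)](b''+\xi_0^2b)$. By construction,
$$[p_0](w-\cQ_\cP F)+[s_0]\mu=[1-\Pi_0]F.$$
The spectra of $w-\cQ_\cP F$ and $\mu$ avoid a neighborhood of $0$, so these functions have bounded primitives. Integrating by parts, we may replace $[p_0]$ and $[s_0]$ by $\cP$ and $\cS$ at the cost of $O_1(1/L)$. We conclude with Lemma \ref{lem-log}.\cqfd

\section{The problem with friction}
Fix a balanced, non-degenerate configuration whose lines avoid the origin. There are pairwise skew lines $\ell_i(y)$, depending smoothly on $y$ in a small closed ball about $0$ in $W$, such that $\sum A(\ell_i(y))=y$. On each of them choose a point $\gamma(0)$ and a frame, with $e(0)$ along the line, continuously in $y$. Let
$$\eta=t^{-1/3}+\frac M{\eps L},$$
where the constant $M$ will be fixed before $\eps$. The unknowns are:
\begin{itemize}
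\item the parameter $y$,
\item for each $p\in P$, a body $D_p$ whose radial function lies in a small closed ball about $1$ in $C^{2,\alpha}$,
\item for each line, a number $\lambda(0)$ and functions $k_1,\kappa_1,F,H$ with $\langle H\rangle=0$ and
\begin{equation}\label{eq-set}
\begin{gathered}
|\lambda(0)/\eps-1|\leq t_0^{-1/2},\qquad|k_1|,|\kappa_1|,|\kappa_1'|\leq\frac\eta{Lt},\qquad|k_1'|\leq L^{-2},\\
|F|_1\leq rt^{-3/4},\qquad|H|_1\leq L^{-1}t^{-3/2}.
\end{gathered}
\end{equation}
\end{itemize}
They form a convex set, which is compact for locally uniform convergence.

\subsection{The axes}
We define the $m$ axes together. They have $2m$ ends, indexed by $j$. The radius and outward direction of an end are the functions of $|\sigma|$ given by $\lambda_j=\lambda(\pm|\sigma|)$ and $e_j=\pm e(\pm|\sigma|)$. Let $\tau=\log t$, so $\tau'=\sigma/(L^2t)$. Along the end $i$ we require $k=k_*+k_1$ and $\kappa=\kappa_*+\kappa_1$, where
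$$k_*=\tau'\Big(\frac12\sum_j\frac{\lambda_j}{\lambda_i}-1\Big),\qquad\kappa_*\cdot\theta=2|\tau'|\sum_{j\neq i}\frac{\lambda_j}{\lambda_i}\,\frac{(e_i-e_j)\cdot\nu}{|e_i-e_j|^2}.$$
This is a system of ordinary differential equations in $|\sigma|$.

\begin{lemma}\label{lem-axes}
For small $\eps$, the solution exists for all $\sigma$, and
$$\lambda_j=(1+o(1))\,\eps\,(t/t_0)^{m-1},\qquad|e_i-e_j|\geq c\quad(i\neq j),$$
where $c>0$ does not depend on $M$.
\end{lemma}
Proof: Note that $\int\eta\,d\sigma/(Lt)=o(1)$. The normalized radii $a_j=\lambda_j\eps^{-1}(t/t_0)^{1-m}$ satisfy, for $\sigma\geq0$,
$$a_i'=\frac{\tau'}2\sum_j(a_j-a_i)+O\Big(\frac{\eta\,a_i}{Lt}\Big).$$
Considering their maximum and minimum, we get $a_j=1+o(1)$. Also $(a_i-a_j)'=-m\tau'(a_i-a_j)+O(\eta/(Lt))$, so $\int\tau'|a_i-a_j|\,d\sigma=o(1)$.

Let $\mathcal W=\sum_{i<j}\log(2/|e_i-e_j|)$. As long as $\mathcal W\leq\mathcal W(0)+1$, we have $e_i'=-2\tau'\nabla_i\mathcal W$ up to an error whose integral is $o(1)$. Hence $\mathcal W\leq\mathcal W(0)+o(1)$ for all $\sigma$.\cqfd

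\medskip

Define $w,\mu$ by \eqref{eq-wmu} and put $v=\cR H$. Then \eqref{eq-hyp} holds. The axes converge locally to the lines $\ell_i(y)$, and
$$\gamma(\sigma)=\gamma(0)+\lambda\sigma\,\big(e+O(1/t)\big).$$
Together with Lemma \ref{lem-axes}, this shows that the tubes are properly embedded and disjoint, and that $1+|\gamma|$ is comparable to $\lambda L$. It also shows that the other tubes, and the part of the same tube where $\chi(\sigma,\cdot)\neq1$, are at distance at least $c\lambda L$ from $\gamma(\sigma)$.

\subsection{The far potential}
Let $\rho=\eps t_0$. Let $\mathfrak m$ be the charge of all the tubes, and let $u_p$ be the potential of the area measure of $\partial(p+\rho D_p)$. Define
$$u(z)=\rho-\int\big(G(z-\wt z)-G(\wt z)\big)\,d\mathfrak m(\wt z)-\sum_{p\in P}u_p(z).$$
The integral converges, since $\lambda$ grows like a power of $\log|\gamma|$. Along a given tube, let $V_\sigma=u+\Phi_\sigma$, and define $V(\sigma)\in\R$ and $E(\sigma)\in\R^2$ by
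$$V=V_\sigma(\gamma),\qquad E\cdot\theta=\nabla V_\sigma(\gamma)\cdot\nu.$$

\begin{lemma}\label{lem-far}
We have $V(0)=\rho+O(\eps)$, $V''=O(\lambda/L^2)$, $E'=O_0(L^{-2})$, and
\begin{equation}\label{eq-uX}
u(X)/\lambda=V/\lambda+(1+w)E\cdot\theta-N+O_1(L^{-2}).
\end{equation}
Moreover, with $C_0$ independent of $M$,
\begin{equation}\label{eq-far}
\Big|\frac{V'}\lambda-\frac\sigma{L^2}-tk_*\Big|+|2E-t\kappa_*|\leq\frac C{Lt}+\frac{C_0}{\eps L^2}.
\end{equation}
\end{lemma}
Proof: The function $V_\sigma$ is harmonic in the ball of radius $c\lambda L$ about $\gamma(\sigma)$. In the ball of half this radius, differentiation under the integral gives
$$\nabla_z^i\partial_\sigma^jV_\sigma=O\big(\lambda(\lambda L)^{-i}L^{-j}\big)\qquad\mbox{for $i+j\geq1$.}$$
This proves the first assertions, and \eqref{eq-far} when $\eps L$ is bounded.

When $\eps L$ is large, we compare with the following model. Replace the end $j$ by the ray $\R_+e_j$ with linear density $2\pi\lambda_j$, where $e_j$ and $\lambda_j$ are frozen at the given value of $|\sigma|$, and replace $L$ by $|\cdot|$ in $\chi$. In the integrals for $V'/\lambda$ and $E$, the parameter $\wt\sigma$ has weight $O((L+\wt L)^{-2})$. Between $\sigma$ and $\wt\sigma$, both $e_j$ and $\log\lambda_j$ vary by $O(|\log(\wt t/t)|)$. So freezing costs $O(1/(Lt))$. The points $\gamma(0)$, the thickness of the tubes, the change of cutoff and the convex bodies cost at most $C_0/(\eps L^2)$.

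In the model, a ray $j\neq i$ contributes $\frac12\lambda_j\log(|z|-z\cdot e_j)$ to $V_\sigma(z)$, up to a constant. At $z=|z|e_i$, the radial derivative of this function is $\lambda_j/(2|z|)$. Its derivative along $\nu$ is $\lambda_j(e_i-e_j)\cdot\nu/(|z|\,|e_i-e_j|^2)$. By scaling, the truncated ray $i$ contributes $\frac12\lambda_i\log|z|$ to $V$, up to a constant, and nothing to $E$. Since $|z|=\lambda_i|\sigma|$, we obtain \eqref{eq-far}.\cqfd

\subsection{The fixed point}
\begin{proposition}\label{prop-fixed}
If $M$ is large and $\eps$ is small, the unknowns can be chosen so that $u=0$ on the boundary of each tube, $\lambda\Theta=V$ along each tube, and $u=0$ in each body $p+\rho D_p$. This body has barycenter $p$.
\end{proposition}
Proof: We define new values of the unknowns, marked with a hat. For each tube, let
$$\wh k=\frac{V'/\lambda-\Theta'}\Theta,\qquad\wh\kappa=\kappa_E+\cQ_\cT H_1,$$
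and put
\begin{gather*}
\wh\lambda(0)=V(0)/\Theta(0),\qquad\wh k_1=\wh k-k_*,\qquad\wh\kappa_1=\wh\kappa-\kappa_*,\\
\wh F=F+\frac{\langle u(X)\rangle-V}\lambda+\Theta,\qquad\wh H=H+\frac{u(X)-\langle u(X)\rangle}\lambda+\cT(\kappa-\wh\kappa)\cdot\theta.
\end{gather*}
We check \eqref{eq-set}. First, $\wh\lambda(0)=\eps(1+O(1/t_0))$. By \eqref{eq-Theta}, \eqref{eq-far} and Lemma \ref{lem-transverse},
$$|\wh k_1|+|\wh\kappa_1|+|\wh\kappa_1'|\leq\frac1{Lt}\Big(Ct^{-1/2}+\frac{C_1}{\eps L}\Big),$$
where $C_1$ does not depend on $M$. We take $M=C_1$. The bounds for $V''$ and $\Theta''$ give $\wh k_1'=O(t^{-1/2}L^{-2})$. By \eqref{eq-uX} and Lemmas \ref{lem-near}, \ref{lem-transverse} and \ref{lem-osc},
\begin{align*}
\wh F&=F-\cP w-\cS\mu+O_1(r/t)=O_1(r/t),\\
\wh H&=H+E\cdot\theta-\cP v-\cT\wh\kappa\cdot\theta+O_1(L^{-1}t^{-2})=O_1(L^{-1}t^{-2}).
\end{align*}
So \eqref{eq-set} holds for small $\eps$.

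For $p\in P$, the function $h_p(z)=\rho^{-1}(u+u_p)(p+\rho z)-1$ is harmonic and $O(1/t_0)$ in $B_3$. Let $\wh D_p$ and $\omega_p$ be given by Lemma \ref{lem-sphere}. The measure $\mathfrak m/\eps$ converges locally to $2\pi$ times the length measure of the lines $\ell_i(y)$. By Lemma \ref{lem-axes}, the field of its distant part is uniformly small near $P$. The other bodies create a field $O(\rho^2)=o(\eps)$ near $p$. Since $\omega_p$ is the mean of $\nabla h_p$, we get $(\omega_p)_{p\in P}=\eps(y+o(1))$. So
$$\wh y=y-\eps^{-1}(\omega_p)_{p\in P}$$
lies in our ball of $W$.

We have defined a map from the set of unknowns to itself. In this set, locally uniform convergence implies local convergence in the H\"older spaces of any smaller exponent, and all our integrals have uniformly small tails. So the map is continuous, and it has a fixed point by the Schauder--Tychonoff theorem.

At a fixed point, $\wh k=k$ says that $(\lambda\Theta)'=V'$, and the value of $\lambda(0)$ gives $\lambda\Theta=V$. Then $\wh\kappa=\kappa$, $\wh F=F$ and $\wh H=H$ give $u(X)=0$. Finally $\omega_p=0$, so $u=0$ in $p+\rho D_p$.\cqfd

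\section{The friction vanishes}\label{section-friction}
\begin{proposition}\label{prop-friction}
For small $\eps$, the solution given by Proposition \ref{prop-fixed} satisfies $|b'|<r/2$ on every tube. Consequently $d=0$ and $\mu=0$.
\end{proposition}
Proof: Suppose that $|b'|\geq r/2$ at a point $\sigma_1$ of some tube, for a sequence $\eps\to0$. By symmetry, assume $\sigma_1>0$. By \eqref{eq-osc}, $|b|+|b'|=o(r)$ on bounded intervals, so $\sigma_1\to\infty$. After extraction, $b(\sigma_1+\cdot)/r(\sigma_1)$ converges locally in $C^1$ to
$$\Psi(\sigma)=a\cos(\xi_0\sigma+\vartheta),\qquad a\neq0.$$
Let $\cA$ be the value of $\lambda^3r^2$ at $\sigma_1$. By Lemma \ref{lem-axes}, $\lambda^3r^2$ is proportional to $t^{3m-7}$ up to a factor $1+o(1)$. Since $m\geq3$, on the interval $I=\{|\sigma|\leq3L(\sigma_1)\}$ we have
\begin{equation}\label{eq-action}
\lambda^3r^2\leq C\cA,\qquad\int_I\lambda^3r^2\,\frac{d\sigma}{Lt}\leq C\cA.
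\end{equation}

From now on we work with the straight tube having the same $k,w,\mu$, and we use $(q,w)$ as variables in place of $(\mu,w)$. Let $N_{00}$ be the value of $N_0$ for $(q,w)=(1,0)$. It differs from $N_0[k,0,0]$ by $O_1(t/L^2)$. Proposition \ref{prop-fixed}, together with \eqref{eq-uX}, \eqref{eq-a} and \eqref{eq-d}, gives
\begin{equation}\label{eq-g}
N_0=t_*+Q+O_1(L^{-3/2}),\qquad g:=N_0-N_{00}=-f+O_1(L^{-3/2}).
\end{equation}
Let $\beta=|\wt s-s|\big/\big(|x|\sqrt{\lambda\wt\lambda}\big)$ and $Z=(\lambda/\wt\lambda)^{1/2}(1+w)-(\wt\lambda/\lambda)^{1/2}(1+\wt w)$. The normalized interaction of two circles of the tube is
$$K=\frac1{4\pi}\int_0^{2\pi}\Big(\beta^2x^2+Z^2+4(1+w)(1+\wt w)\sin^2\tfrac\phi2\Big)^{-1/2}d\phi.$$
Consider the Lagrangian
$$\cL=-\iint\chi\,(\lambda\wt\lambda)^{3/2}K\,q\wt q\,d\sigma\,d\wt\sigma+\int\lambda^3\Big(2N_{00}\,q-\tfrac12(1+w)^2\Big)d\sigma.$$
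It is only formal, but its compactly supported variations are well defined:
\begin{equation}\label{eq-var}
\delta\cL=\int\lambda^3(-2g\,\delta q+\cF\,\delta w)\,d\sigma,\qquad\cF=-2q\,\partial_{\rm rad}\Phi_\sigma-(1+w).
\end{equation}
Here $\partial_{\rm rad}\Phi_\sigma$ is the principal value of the radial derivative at $X(\sigma,\theta)$.

Fix a smooth $\varphi_0\geq0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\varphi(\sigma)=\varphi_0(\sigma)\varphi_0(\sigma_1-\sigma)$. We use the variation
$$\delta\zeta_1=(\varphi\zeta_1)',\qquad\delta\zeta_2=\varphi\zeta_2',\qquad\mbox{where }\ \zeta=\lambda^{3/2}(q-1,w).$$
We compute $\delta\cL$ in two ways. The computations are legitimate for smooth $(q,w)$. Neither final expression contains $q'$ or $w''$, so their equality extends to our case by approximation. The two claims below contradict each other, which proves the proposition.

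\begin{claim}\label{claim-work}
$\delta\cL\geq-o(\cA)$.
\end{claim}
Fix $\sigma_0$. The function $\Phi_{\sigma_0}$ is harmonic inside the tube, with boundary values $\lambda N_0+(\Phi_{\sigma_0}-\Phi_\sigma)(X)$. The last term only involves charges at distance comparable to $\lambda L$. By \eqref{eq-g} and Lemma \ref{lem-near}, for $|\sigma-\sigma_0|\leq L^{1/2}$ these boundary values agree with an affine function of $s$ up to $O_1\big(\lambda L^{-3/2}(1+|\sigma-\sigma_0|^2)\big)$. Harmonic measure decays exponentially in $\sigma$ along the tube. By the maximum principle and the boundary $C^{1,\alpha}$ estimate, the radial derivative of $\Phi_{\sigma_0}$ at $X(\sigma_0,\theta)$, taken from inside, is $O(L^{-3/2})$.

The principal value of the gradient is the inner limit minus $\frac12(1+\mu)\mathbf n$, and $q\,\mathbf n_{\rm rad}=(1+\mu)(1+w)$. Therefore
\begin{equation}\label{eq-cF}
\cF=(1+w)(2\mu+\mu^2)+O(L^{-3/2}).
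\end{equation}
The same argument gives $\cF=O(L^{-3/2})$ for $(q,w)=(1,0)$.

The first term of \eqref{eq-var} equals $2\int(\lambda^{3/2}g)'\varphi\zeta_1$. By \eqref{eq-g}, it is $O(\int_I\lambda^3re^{-\sqrt t}d\sigma/L)$, which is $o(\cA)$ by \eqref{eq-action}. The error in \eqref{eq-cF} also contributes $o(\cA)$. Using Lemma \ref{lem-osc}, we are left with
$$\int\mu\,Y=\int d\cdot[\Pi p_*/s_0]Y,\qquad Y=\lambda^3\varphi\,(2b'+o(r)).$$
The kernel of $[\Pi p_*/s_0]$ is a Schwartz function, and $b''+\xi_0^2b=o(r)$. So, with $c=2p_*(\xi_0)/s_0(\xi_0)>0$,
$$[\Pi p_*/s_0]Y=\lambda^3\varphi\,(c\,b'+o(r))+O\big(\lambda^3r\,(1+\mathrm{dist}(\sigma,\{0,\sigma_1\}))^{-2}\big).$$
The last term contributes $o(\cA)$, because $d=o(r)$. Wherever $\varphi d\neq0$, we have $|b'|\geq r/2$ and $db'>0$. So the first term has a non-negative contribution. This proves Claim \ref{claim-work}.

\begin{claim}\label{claim-flux}
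$\delta\cL=-(c\,a^2+o(1))\,\cA$ for a constant $c>0$.
\end{claim}
Our variation transports the function $\zeta_2$ and the density $\zeta_1d\sigma$ by the flow of $\varphi$. Change variables by this flow. Then $\zeta$ is frozen, the coefficients are differentiated by $-\mathcal X$, where $\mathcal X=\varphi\partial_\sigma+\wt\varphi\partial_{\wt\sigma}$, and the Jacobians produce factors $\varphi'$ and $\wt\varphi'$.

Expand $\cL$ in powers of $\zeta$. The linear term contributes $o(\cA)$, since $g=0$ and $\cF=O(L^{-3/2})$ at $\zeta=0$. The volume integral has one more term, $-\frac12\int\zeta_2^2$, which contributes $\frac12\int\varphi'\zeta_2^2$. For the other terms, we write $K=(K-J/\beta)+J/\beta$.

\medskip

{\em The short range part.} The kernel $K-J/\beta$ is bounded by a multiple of the integrable function $S(x)=\log(2+1/|x|)(1+|x|)^{-3}$. This remains true when $\zeta$ is multiplied by a complex number of modulus at most $c/r$, because the expression under the square root keeps a real part of the same size. We have
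\begin{equation}\label{eq-X}
\begin{gathered}
\mathcal Xx=\wt\varphi-\varphi,\qquad\mathcal X\log\lambda=O\Big(\frac1{Lt}\Big),\qquad|\mathcal X\beta|+|\mathcal X\chi|=O\Big(\frac{|x|}{L^2}\Big),\\
\mathcal X\log(\wt\lambda/\lambda)=O\Big(\frac{|x|}{L^2}+\frac{|\wt\varphi-\varphi|}L\Big).
\end{gathered}
\end{equation}
By Cauchy's estimates, the terms of degree at least three contribute at most
$$C\iint_{I\times I}\lambda^3r^3S(x)\Big(\frac1{Lt}+\frac{|x|}{L^2}+|\varphi'|+|\wt\varphi'|+\frac{|\wt\varphi-\varphi|}{|x|}\Big)\mathbf 1_{|x|\leq L/2}\,d\sigma\,d\wt\sigma,$$
which is $o(\cA)$ by \eqref{eq-action}.

In the terms of degree two, the factor $(\lambda\wt\lambda)^{3/2}$ has been absorbed into $\zeta$. They depend on $\lambda$ only through $\beta$ and $\wt\lambda/\lambda$, so $\mathcal X\log\lambda$ does not appear. By \eqref{eq-X}, the derivatives of $\beta$, $\wt\lambda/\lambda$ and $\chi$ contribute $o(\cA)$. Each remaining term contains $\varphi'$, $\wt\varphi'$ or $(\wt\varphi-\varphi)/x$. These integrals are concentrated near $0$ and $\sigma_1$, with uniformly small tails.

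\medskip

{\em The long range part.} This part of $\cL$ has degree two, and its quadratic term is $-\iint\chi(J/\beta)\zeta_1\wt\zeta_1$. It contributes $\iint(\cH_0+\cH_1)\zeta_1\wt\zeta_1$, where
$$\cH_0=(\chi/\beta)(\wt\varphi-\varphi)J'(x),\qquad\cH_1=J\,\mathcal X(\chi/\beta).$$
By Lemma \ref{lem-osc}, $q-1=[\Pi]b+\mu+O(rt^{-3/4})$, and the spectrum of $[\Pi]b+\mu$ avoids a neighborhood of $0$. So we can write
$$\zeta_1=Y_1'+Y_2,\qquad|Y_1|+|Y_1'|=O(\lambda^{3/2}r),\qquad Y_2=O(\lambda^{3/2}rt^{-3/4}).$$
We have $\cH_1=O(L^{-2})$, and each of the two transitions of $\varphi$ contributes $O(t)$ to $\iint|\cH_0|$. By \eqref{eq-action}, the term with $Y_2\wt Y_2$ is therefore $O(t_0^{-1/2}\cA)$.

In the terms containing $Y_1'$, integrate by parts once. The second derivatives of $\chi/\beta$ are $O(L^{-2})$, so
\begin{gather*}
|\nabla\cH_1|\leq CL^{-2}\big((1+|x|)^{-1}+|\varphi'|+|\wt\varphi'|\big),\\
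|\nabla\cH_0|\leq C\,\frac{|\varphi'|+|\wt\varphi'|}{(1+|x|)^2}+C\,\frac{|\wt\varphi-\varphi|}{(1+|x|)^3}.
\end{gather*}
Hence $\cH_1$ contributes $o(\cA)$, and the contribution of $\cH_0$ is again concentrated near $0$ and $\sigma_1$.

\medskip

{\em The limit.} Near $0$, $\zeta/\sqrt\cA$ tends to zero. Near $\sigma_1$, it tends to $(\Psi,\Psi)$. By dominated convergence, $\delta\cL/\cA$ tends to the value $\mathcal M(\varphi)$ of the same quadratic expression for the unit cylinder, with $\chi=1$, $\zeta=(\Psi,\Psi)$ and $\varphi(\sigma)=\varphi_0(-\sigma)$.

On the cylinder, the perturbation $\zeta=(1,1)\cos\xi\sigma$ has $\mu=0$ to first order. It produces $g=p_0\cos\xi\sigma$. Extending $g$ harmonically inside the cylinder, we find $\cF=-2p_0\,(\xi I_1/I_0)\cos\xi\sigma$. By \eqref{eq-var}, the mean of the quadratic part of $\cL$ per unit length is
$$\overline{\cL}(\xi)=-\tfrac12\,p_0(\xi)\big(1+\xi I_1(\xi)/I_0(\xi)\big).$$
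We also see that $(\Psi,\Psi)$ is a critical point of this quadratic part, since $p_0(\xi_0)=0$.

So the linear functional $\mathcal M$ vanishes on compactly supported $\varphi$. It also vanishes on constants, hence it is a multiple of $\int\varphi'$. Averaging over translates of $\varphi$, the factor is the mean variation per unit length for $\varphi(\sigma)=\sigma$. That variation dilates the frequency, and it multiplies $\zeta_1$ by a constant, which has no effect at a critical point. Thus
$$\mathcal M(\varphi)=a^2\xi_0\,\overline{\cL}{}'(\xi_0)\int\varphi'.$$
Here $\overline{\cL}{}'(\xi_0)>0$ because $p_0'(\xi_0)<0$, and $\int\varphi'=-1$. This proves Claim \ref{claim-flux} and Proposition \ref{prop-friction}.\cqfd

\medskip

Proof of Theorem \ref{thm-gluing} for $n=3$: Let $\Omega$ be the complement of the tubes and the bodies. It is connected. Since $\mu=0$, $\Delta u$ is the area measure of $\partial\Omega$. Inside a tube, $u$ is harmonic, vanishes on the boundary and grows at most polynomially in $\sigma$. By the exponential decay of harmonic measure, it is zero there. In view of Proposition \ref{prop-electro}, it remains to prove that $u>0$ in $\Omega$.

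Suppose that $\gamma(\sigma)$ is the point of the axes closest to $z$, and that $2\lambda\leq|z-\gamma|\leq c\lambda L$ with $c$ small. Then $V_\sigma(z)=\lambda t+O(\lambda)$ because $V=\lambda\Theta$, while $\Phi_\sigma(z)=\lambda\log(\lambda L/|z-\gamma|)+O(\lambda)$ by \eqref{eq-hyp}. So
$$u(z)=\lambda\log(|z-\gamma|/\lambda)+O(\lambda).$$
A point $z$ farther from the axes can be joined to such a point by a path of length $O(1+|z|)$ along which the field of the tubes is $O(\lambda/(1+|z|))$. Hence
$$u(z)=\lambda t+O(\lambda)-\sum u_p(z),$$
where $\lambda$ and $t$ are taken at a parameter with $\lambda L$ comparable to $1+|z|$. Now $\lambda t\geq(1-o(1))\rho$, and $\sum u_p\leq(\frac12+o(1))\rho$ at distance at least $2\rho$ from $P$.

So $u>0$ outside collars of width $C\lambda$ around the tubes and of width $C\rho$ around the bodies. In these collars, $u>0$ by the maximum principle. The same formulas and Lemma \ref{lem-axes} give the growth $(\log s)^m$.\cqfd

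\section{The case $n\geq4$}\label{section-higher}
The kernel $|x|^{2-n}$ is now integrable at infinity along a line, so the radius need not vary. We keep the notation of Section \ref{section-tube}, with $\theta\in\S^{n-2}$ and $\kappa\in\R^{n-1}$, and take
$$\lambda\equiv\eps,\qquad r\equiv\eps^{1/4},\qquad\rho=\frac{n-2}{n-3}\,\eps,\qquad u=\frac\eps{n-3}-G*\mathfrak m-\sum u_p.$$
We define $N_0$, $\cP$, $\cS$, $\cT$ without cutoff, so that $N_0=\frac1{n-3}$ for the cylinder.

A small normal displacement $Y$ of the axis gives $\kappa=Y''$, and is equivalent to $v=Y\cdot\theta$. So $\cT=[p_\cT]$ with $p_\cT=-p_1/\xi^2$. By \eqref{eq-symbols}, $p_0$ and $p_\cT$ are positive at $0$, and their second derivatives are measures near $0$. Hence $\cQ_\cP=[\Pi_0/p_0]$ and $\cQ_\cT=[\Pi_0/p_\cT]$ have kernels $O((1+|x|)^{-2})$.

The unknowns are $y$, the bodies $D_p$, and for each line two functions with
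$$|F|_1\leq r^{7/4},\qquad|H|_1\leq L^{-3/2},\qquad\langle H\rangle=0.$$
Put $\kappa=\cQ_\cT H_1$ and $v=\cR H$. Both are $O_1(L^{-3/2})$. Since $\int|\kappa|=O(\eps^{1/2})$, the directions of the axes stay close to those of the lines, and the tubes are separated as before. Define $b,w,\mu$ by \eqref{eq-osc} and \eqref{eq-wmu}, with $r^{3/2}$ in place of $rt^{-1/2}$. The proof of Lemma \ref{lem-osc} gives $w=O_1(r)$, $\mu=O_1(r^{3/2})$ and $|w-b|+|w'-b'|=o(r)$. The linear equations now hold exactly:
$$\cP w+\cS\mu=F,\qquad\cP v+\cT\kappa\cdot\theta=H.$$

Split the charges with $\chi$ and expand as in the proof of Lemma \ref{lem-near}. The term coming from $D_2$ is $O_1(L^{-3}\int_1^Lx^{4-n}dx)=O_1(L^{-2})$. The term of order one is $\cP v+\cT\kappa\cdot\theta+O_1(rL^{-3/2})$. The far charges, of the actual configuration or of the straight tube, have normalized potential $O(L^{3-n})$ on the tube, with derivatives $O_0(L^{2-n})$. Altogether,
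$$\frac{u(X)}\eps=\frac1{n-3}+g-N_0-H+\wh H,$$
where $g$ is a function of $\sigma$, and
$$g=O(L^{-1}),\qquad g'=O_0(L^{-2}),\qquad\langle\wh H\rangle=0,\qquad\wh H=O_1(rL^{-3/2}).$$
Since $N_0=\frac1{n-3}+F+O_1(r^2)$, the function $\wh F=F+\langle u(X)\rangle/\eps$ is $O_1(r^2)$.

Apply Lemma \ref{lem-sphere} to $h_p(z)=\rho^{-1}(u+u_p)(p+\rho z)-\frac1{n-2}$, which is $O(\eps^{n-3})$. As before, $(\omega_p)_{p\in P}=\eps^{n-2}(y+o(1))$. Put $\wh y=y-\eps^{2-n}(\omega_p)_{p\in P}$. We obtain a continuous self-map of the set of unknowns. At a fixed point, $u$ vanishes in the bodies and on the tubes, and $N_0=\frac1{n-3}+g$.

\medskip

To see that $\mu=0$, scale so that $\lambda=1$ and argue as in Proposition \ref{prop-friction}. We take $\cA=r^2$, $q=(1+\mu)(1+w)^{n-2}\sqrt{1+w'^2}$ and
$$\cL=-\iint Kq\wt q\,d\sigma\,d\wt\sigma+\int\Big(\frac{2q}{n-3}-\frac{(1+w)^{n-1}}{n-1}\Big)d\sigma,$$
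where $K=\int G(X-\wt X)\,d\wt\theta$ for the straight tube. The potential of this tube has boundary values $\frac1{n-3}+g$, so its inner gradient is $O(L^{-2})$. Thus \eqref{eq-var} holds with $\cF=(1+w)^{n-2}(2\mu+\mu^2)+O(L^{-2})$. The contributions of $g'$ and of this error are $O(r\int L^{-2}d\sigma)=O(r\eps)=o(\cA)$. The friction term is estimated as before, so Claim \ref{claim-work} holds.

In Claim \ref{claim-flux}, the whole kernel is of short range, with $S(x)=\log(2+1/|x|)(1+|x|)^{2-n}$. As $\cL$ is translation invariant, only the terms containing $\varphi'$, $\wt\varphi'$ or $\wt\varphi-\varphi$ appear. The limit of $\zeta/r$ near $\sigma_1$ is $((n-2)\Psi,\Psi)$, and
$$\overline{\cL}(\xi)=-\tfrac12\,p_0(\xi)\big(n-2+\xi I_{l+1}(\xi)/I_l(\xi)\big),\qquad l=\tfrac{n-3}2.$$
Again $\overline{\cL}{}'(\xi_0)>0$, so Claim \ref{claim-flux} holds, and $\mu=0$.

As for $n=3$, $u=0$ inside the tubes. At distance at least $2\eps$ from the axes and $2\rho$ from $P$, the total potential is at most $(\frac12+o(1))\frac\eps{n-3}$. So $u>0$ there, and then in all of $\Omega$ by the maximum principle. Clearly $u<\frac\eps{n-3}$. By Proposition \ref{prop-electro}, this completes the proofs of Theorems \ref{thm-gluing} and \ref{thm-main}.\cqfd

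\end{document}
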